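\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mathpazo}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\AC}{\mathrm{AC}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\mc}{\mathcal}

\title{On Fooling $\AC^0$ without Probabilistic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harsha and Srinivasan, building on work of Braverman and Tal, proved that $(\log s)^{O(d)}\cdot\log(1/\eps)$-wise independence $\eps$-fools circuits of size $s$ and depth $d$. We give a simpler proof. It keeps one ingredient of the earlier argument, the Fourier tail bound for $\AC^0$, and replaces all the others with a short induction that uses linearity and the triangle inequality. We also include a proof of the tail bound, so no result about circuits is assumed.

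The simpler proof gives a better bound: $O(\log s)^{d-1}\cdot\log(s/\eps)$-wise independence suffices. This answers the question of Harsha and Srinivasan of whether the exponent of $\log s$ can be lowered to $d+O(1)$.
\end{abstract}

\section{Motivation and Results}

This paper concerns the amount of independence needed to fool small-depth circuits. Our circuits have AND and OR gates, with negations allowed anywhere at no cost. We write $\AC^0(s,d)$ for the circuits of depth at most $d$ with at most $s$ gates, each of fan-in at most $s$. (Remark~\ref{rem:fanin} removes the bound on the fan-in.) Throughout, $s\geq 4$, $d\geq 1$, $0<\eps\leq 1/2$, and logarithms are to base $2$.

\paragraph{Bounded independence and $\AC^0$.}
A distribution $\mu$ on $\{0,1\}^n$ is \emph{$K$-wise independent} if every set of at most $K$ coordinates is uniformly distributed. It \emph{$\eps$-fools} $f$ if $|\E_\mu f-\E f|\leq\eps$, where an expectation without a subscript is over the uniform distribution.

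Linial and Nisan~\cite{LN} conjectured that polylogarithmic independence fools $\AC^0$. Bazzi~\cite{Bazzi} proved this for depth $2$, and Razborov~\cite{Raz09} simplified his proof. Braverman~\cite{Braverman} settled all depths with $K=(\log(s/\eps))^{O(d^2)}$, and Tal~\cite{Tal} reduced the exponent to $O(d)$. Harsha and Srinivasan~\cite[Corollary 14]{HS} then obtained $K=(\log s)^{O(d)}\cdot\log(1/\eps)$, which has the optimal dependence on $\eps$. This is the result for which their polynomial constructions were designed, and we take it as the main theorem of~\cite{HS}. We prove it in a stronger form.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that every circuit in $\AC^0(s,d)$ is $\eps$-fooled by every $K$-wise independent distribution with
\[
K\ \geq\ c^d(\log s)^{d-1}\cdot\log(s/\eps).
\]
\end{theorem}

Since $\log(s/\eps)\leq 2\log s\cdot\log(1/\eps)$ and $\log s\geq 2$, their theorem follows.

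\begin{corollary}[Harsha and Srinivasan~\cite{HS}]\label{cor:HS}
$\AC^0(s,d)$ is $\eps$-fooled by $(\log s)^{O(d)}\cdot\log(1/\eps)$-wise independence.
\end{corollary}

The proof in~\cite{HS} gives the exponent $3d+O(1)$. That paper reports an improvement by Tal to $2.5d+O(1)$, the best earlier bound we know of, and asks whether $d+O(1)$ is possible. Theorem~\ref{thm:main} gives $O(\log s)^{d}\cdot\log(1/\eps)$. For fixed $d$ and $2^{-\sqrt s}\leq\eps\leq 1/s$, it matches up to a constant factor the lower bound $\Omega((\log s)^{d-1}\log(1/\eps))$ given by Mansour's example, an AND of disjoint parities (see~\cite{LV,HS}).

\paragraph{Comparison to earlier proofs.}
As far as we know, every earlier proof for general depth follows Braverman's plan. For Corollary~\ref{cor:HS}, the steps are these.
\begin{enumerate}
\item Construct a probabilistic polynomial for the circuit~\cite{BRS,Tarui}, and bound its values on the inputs where it errs.
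\item Construct a witness circuit that detects those inputs~\cite{Braverman}.
\item Reduce the error by a majority vote among copies of the polynomial, and combine their witnesses with the approximate majority circuits of Ajtai and Ben-Or~\cite{AB,HS}.
\item Approximate the resulting witness circuit in $L_2$, using Tal's form~\cite{Tal} of the Fourier tail bound of Linial, Mansour and Nisan~\cite{LMN}.
\item Combine the two kinds of approximation into a one-sided one~\cite{Braverman}.
\end{enumerate}
We use only the tail bound from step 4. Lemma~\ref{lem:support} and its corollary take the place of steps 1, 2, 3 and 5. A reader who grants the tail bound, as~\cite{HS} does, needs only Section~\ref{sec:fool}. Section~\ref{sec:tails} proves the tail bound from first principles, by known methods.

Probabilistic polynomials play no part in our proof. Since the upper bounds of~\cite{HS} on their degree have other uses, Appendix~\ref{app:pp} records a condensed proof of them. We do not treat the separate lower bound of~\cite{HS} for the OR function.

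\paragraph{Comparison to other PRGs for $\AC^0$.}
For $n\leq s$, Theorem~\ref{thm:main} and the usual $K$-wise independent sample spaces give a pseudorandom generator of seed length $O(\log s)^d\cdot\log(s/\eps)$. Lyu's generator~\cite{Lyu}, which is designed for $\AC^0$, has a seed shorter by a factor of about $\log s/\log\log s$ for fixed $d$. Theorem~\ref{thm:main}, on the other hand, applies to every $K$-wise independent distribution.

\subsection{Proof ideas}

Let $\wt f$ be the Fourier expansion of $f$ truncated at degree $k$, and let $\mu$ be $(2k+1)$-wise independent. The tail bound says that $\wt f$ is close to $f$ under the uniform distribution. We show that this same polynomial is close to $f$ under $\mu$. That suffices, because $\E_\mu\wt f=\E f$.

The statement that can be proved by induction is that \emph{truncation nearly preserves supports}. If $H$ is a conjunction of gates and negated gates, and $H$ vanishes wherever a gate $g$ is $1$, then $\wt H$ is small under $\mu$ on the set where $g$ is $1$. When $g$ is a literal, this is a statement about the mean of the low-degree polynomial $g\wt H^2$, so we may replace $\mu$ by the uniform distribution. When $g$ is an OR, we take a union bound. When $g$ is an AND, we split $H$ according to the first input of $g$ that is $0$. Truncation is linear, so $\wt H$ splits in the same way. The induction never multiplies two approximations, and so the degree does not grow with the depth.

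The closest earlier argument is Razborov's proof of Bazzi's theorem~\cite{Raz09}. It splits a DNF according to its first satisfied term and approximates the resulting conjunctions in $L_2$, and we borrow this splitting. There, each approximation is multiplied by a term, which must therefore have low degree. Our induction has no such requirement. The descent from the output to a literal is that of the Karchmer--Wigderson game~\cite{KW}. For a different top-down use of polynomials, see Karde\c{s} and Rossman~\cite{KR}.

\section{Fourier truncation and bounded independence}\label{sec:fool}

\subsection{Truncation nearly preserves supports}

\paragraph{Notation.}
Every $h:\{0,1\}^n\to\mathbb R$ has a Fourier expansion $h=\sum_S\hat h(S)\chi_S$, where $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$. Fix an integer $k\geq 0$, and put
\[
\wt h=\sum_{|S|\leq k}\hat h(S)\chi_S,\qquad \|h\|=(\E h^2)^{1/2},\qquad \|h\|_\mu=(\E\nolimits_\mu h^2)^{1/2}.
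\]
If $\mu$ is $K$-wise independent, then $\E_\mu P=\E P$ for every polynomial $P$ of degree at most $K$.

\begin{definition}
A \emph{wire} of a circuit is a variable, a gate, or the negation of either, viewed as a function $\{0,1\}^n\to\{0,1\}$. Its \emph{height} is the depth of the subcircuit computing it. A \emph{cell} is a product of any number of wires.
\end{definition}

Fix a circuit in $\AC^0(s,d)$ computing $f$. By De Morgan's laws, every wire that is not a literal is an AND or an OR of at most $s$ wires of smaller height.

\begin{lemma}\label{lem:support}
Let $\mu$ be $(2k+1)$-wise independent, and suppose that $\|H-\wt H\|\leq\delta$ for every cell $H$. If $g$ is a wire of height at most $j$ and $H$ is a cell with $gH\equiv 0$, then
\[
\|g\wt H\|_\mu\leq s^j\delta .
\]
\end{lemma}

\begin{proof}
We use induction on $j$, for all cells at once.

\emph{Case 1: $g$ is a literal.} Then $(g\wt H)^2=g\wt H^2$ has degree at most $2k+1$. Since $gH\equiv0$,
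\[
\|g\wt H\|_\mu=\|g\wt H\|=\|g(\wt H-H)\|\leq\delta .
\]

\emph{Case 2: $g=g_1\vee\dots\vee g_m$.} Then $g_iH\equiv0$ for every $i$, and $g\leq\sum_i g_i$. Hence
\[
\|g\wt H\|_\mu\leq\sum_{i=1}^m\|g_i\wt H\|_\mu\leq s\cdot s^{j-1}\delta .
\]

\emph{Case 3: $g=g_1\wedge\dots\wedge g_m$.} Let $H_i=H\,g_1\cdots g_{i-1}(1-g_i)$. This is a cell, and $g_iH_i\equiv0$. The sum $\sum_iH_i$ telescopes to $H(1-g)=H$, so $\wt H=\sum_i\wt{H_i}$ by linearity. Since $g\leq g_i$,
\[
\|g\wt H\|_\mu\leq\sum_{i=1}^m\|g\wt{H_i}\|_\mu\leq\sum_{i=1}^m\|g_i\wt{H_i}\|_\mu\leq s\cdot s^{j-1}\delta . \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:transfer}
With $\mu$ and $\delta$ as in Lemma~\ref{lem:support}, we have $|\E_\mu f-\E f|\leq\|f-\wt f\|_\mu\leq 2s^d\delta$.
\end{corollary}

\begin{proof}
The first inequality holds because $\E_\mu\wt f=\E\wt f=\E f$. For the second, write
\[
f-\wt f=f\cdot(1-\wt f)-(1-f)\cdot\wt f .
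\]
The truncation of $1-f$ is $1-\wt f$. So Lemma~\ref{lem:support}, applied with $(g,H)=(f,1-f)$ and with $(g,H)=(1-f,f)$, bounds the norm of each term by $s^d\delta$.
\end{proof}

\subsection{Application to $\AC^0$}

Cells are themselves small circuits, so the Fourier tail bound supplies $\delta$. We use the following version of Tal's theorem~\cite{Tal}, which is proved in Section~\ref{sec:tails}. From now on, let
\[
w=\lceil\log s\rceil\qquad\text{and}\qquad t=200^d\,w^{d-1}.
\]

\begin{theorem}\label{thm:tails}
If $h:\{0,1\}^n\to\{0,1\}$ has a circuit of depth at most $d$ with at most $s$ gates, of any fan-in, then $\|h-\wt h\|^2\leq 2^{d+w-k/t}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Delete the gates that have no path to the output. Call a wire \emph{lower} if it is not the output gate or its negation. Lower wires have height at most $d-1$. Replacing $f$ by $1-f$ if necessary, we may assume that $f$ is an AND of lower wires.

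Theorem~\ref{thm:tails} applies to any product $G$ of lower wires, since we can compute $G$ by replacing the output gate with another AND gate. The function $fG$ is also such a product. Every nonzero cell has the form $G$, $fG$ or $G-fG$, so we may take $\delta=2\cdot2^{(d+w-k/t)/2}$.

By Corollary~\ref{cor:transfer}, every $(2k+1)$-wise independent distribution fools $f$ with error at most
\[
2s^d\delta\ \leq\ 2^{\,2+dw+(d+w)/2-k/(2t)}\ \leq\ 2^{\,3dw-k/(2t)} .
\]
This is at most $\eps$ for $k=\lceil 2t(3dw+\log(1/\eps))\rceil$. For this $k$ and a large enough absolute constant $c$, we have $2k+1\leq c^d(\log s)^{d-1}\log(s/\eps)$.
\end{proof}

\begin{remark}\label{rem:fanin}
Theorem~\ref{thm:main} also holds when $s$ bounds only the number of gates. Let $b=\lceil\log(4s/\eps)\rceil$. In each gate that reads more than $b$ distinct literals, keep only $b$ of them. Under any $b$-wise independent distribution, the retained literals force the value of the gate except with probability at most $2^{-b}$. So the output changes with probability at most $\eps/4$, both under $\mu$ and under the uniform distribution. The fan-in is now at most $2s+b$. Run the proof above with error $\eps/2$. The only change is that $s^d$ becomes $(2s+b)^d$, whose logarithm is $O(d\log(s/\eps))$.
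\end{remark}

\section{The Fourier tails of $\AC^0$}\label{sec:tails}

The methods of this section are known. We follow Tal~\cite{Tal} in removing one layer at a time by the multi-switching argument of H\r{a}stad~\cite{Hastad} (see also Impagliazzo, Matthews and Paturi~\cite{IMP}). The counting is by Razborov's encoding method~\cite{Raz95}. Tal's bound has a constant in place of our factor $2^{d+w}$. We can afford this factor, and we need to track only one quantity.

\paragraph{Notation.}
A random restriction $\rho\sim\mc R_p$ treats the variables independently. It leaves each one free with probability $p$, and otherwise sets it to a uniform bit. For $0\leq\eta\leq1$, let
\[
\Phi_\eta(h)=\sum_S(1+\eta)^{|S|}\,\hat h(S)^2 .
\]

\begin{fact}\label{fac:phi}
\emph{(a)} Every set $B$ of variables has an assignment $\beta$ with $\Phi_\eta(h)\leq2^{|B|}\,\Phi_\eta(h|_\beta)$.

\noindent\emph{(b)} $\E_{\rho\sim\mc R_p}\Phi_\eta(h|_\rho)=\Phi_{p\eta}(h)$.
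\end{fact}

\begin{proof}
For $T$ disjoint from $B$, we have $\widehat{h|_\beta}(T)=\sum_{U\subseteq B}\hat h(T\cup U)\chi_U(\beta)$. For uniform $\beta$, Parseval's identity therefore gives
\[
\E_\beta\Phi_\eta(h|_\beta)=\sum_S(1+\eta)^{|S\setminus B|}\,\hat h(S)^2 .
\]
The right side is at least $2^{-|B|}\Phi_\eta(h)$, which proves (a). For (b), let $B$ be the set of variables fixed by $\rho$, and use $\E_B(1+\eta)^{|S\setminus B|}=(1+p\eta)^{|S|}$.
\end{proof}

Let $\mc C(j,u)$ be the class of Boolean functions on $\{0,1\}^n$ computed by circuits of depth at most $j$, with at most $s$ gates of any fan-in, whose inputs are decision trees of depth at most $u$. In particular, $\mc C(0,u)$ consists of single trees. Let $M_\eta(j,u)$ be the maximum of $\Phi_\eta$ over $\mc C(j,u)$.

\begin{lemma}\label{lem:layer}
Let $j\geq1$, $1\leq u\leq w$ and $p=1/(200u)$. Then $M_{p\eta}(j,u)\leq 2M_\eta(j-1,w)$ for all $\eta\in[0,1]$.
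\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
A decision tree of depth $w$ has degree at most $w$ and norm at most $1$, so $M_1(0,w)\leq2^w$. We have $h\in\mc C(d,1)$. Applying Lemma~\ref{lem:layer} once with $u=1$ and then $d-1$ times with $u=w$ gives $\Phi_{1/t}(h)\leq2^{d+w}$. Since $(1+1/t)^t\geq2$,
\[
\|h-\wt h\|^2=\sum_{|S|>k}\hat h(S)^2\leq(1+1/t)^{-k}\,\Phi_{1/t}(h)\leq2^{d+w-k/t}. \qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:layer}}

Fix a circuit for $h\in\mc C(j,u)$. Each bottom gate, meaning a gate that reads only trees, computes a DNF of width at most $u$ or the negation of one. Call these DNFs $F_1,\dots,F_m$, where $m\leq s\leq2^w$. Fix an order on their terms and on the variables in each term.

The \emph{canonical tree} of $F_i$ under a restriction $\sigma$ computes $F_i|_\sigma$ as follows. Find the first term not falsified by $\sigma$ and the answers so far. Stop if there is no such term, or if it has no free variables. Otherwise query all its free variables, which we call a \emph{block}, and repeat.

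Given $\rho$, start with $\sigma=\rho$. As long as some $F_i$ has a canonical tree of depth greater than $w$ under $\sigma$, perform the following \emph{round}, making all choices by a fixed rule.
\begin{itemize}
\item Choose such an $F_i$ and a root-to-leaf path in its tree that queries a set $B$ of more than $w$ variables. Call the answers along this path the \emph{path values}.
\item Extend $\sigma$ by the assignment to $B$ that Fact~\ref{fac:phi}(a) provides for $h|_\sigma$. Call these the \emph{final values}. They need not agree with the path values.
\end{itemize}
Let $N(\rho)$ be the total number of variables set in all rounds. At the end, every bottom gate can be replaced by a tree of depth at most $w$, so $h|_\sigma\in\mc C(j-1,w)$. By the choice of the final values,
\begin{equation}\label{eq:rounds}
\Phi_\eta(h|_\rho)\leq2^{N(\rho)}M_\eta(j-1,w).
\end{equation}

\begin{claim}\label{clm:count}
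$\Pr_{\rho\sim\mc R_p}[N(\rho)=r]\leq4^{-r}$ for every integer $r\geq0$.
\end{claim}

The claim gives $\E_\rho2^{N(\rho)}\leq2$. Averaging \eqref{eq:rounds} and applying Fact~\ref{fac:phi}(b) then proves the lemma.

\begin{proof}[Proof of Claim~\ref{clm:count}]
Suppose $N(\rho)=r$. The blocks on the chosen paths are disjoint and contain $r$ variables in all. Let $\rho^*$ extend $\rho$ by setting each block so as to satisfy the corresponding literals of its term. For each of the $r$ variables, in order, record
\begin{itemize}
\item its position in its term, its path value and its final value;
\item whether it ends a round, ends only a block, or ends neither.
\end{itemize}
There are at most $(12u)^r$ such lists. Record also the index $i$ used in each round. The list determines the number of rounds, which is at most $r/w$, so there are at most $s^{r/w}\leq2^r$ choices of indices. In all, there are at most $(24u)^r$ records.

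We can recover the blocks one at a time from $\rho^*$ and the record. Suppose the earlier blocks are known. In $\rho^*$, overwrite the blocks of earlier rounds with their final values, and the earlier blocks of the current round with their path values. The result extends the restriction under which the next block was selected. Hence it falsifies every term of the current $F_i$ that precedes the term of that block. By the definition of $\rho^*$, it satisfies that term. This identifies the term, and the recorded positions identify the block. Once all blocks are known, freeing them in $\rho^*$ gives $\rho$.

Thus each $\rho^*$ arises from at most $(24u)^r$ restrictions $\rho$ with $N(\rho)=r$. Under $\mc R_p$, each of these has probability $(2p/(1-p))^r$ times that of $\rho^*$. Summing over $\rho^*$,
\[
\Pr[N(\rho)=r]\leq\Big(\frac{48up}{1-p}\Big)^r=\Big(\frac{48u}{200u-1}\Big)^r\leq4^{-r}. \qedhere
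\]
\end{proof}

\section{Open questions}

\paragraph{Large error.}
For constant $\eps$ and fixed $d$, Theorem~\ref{thm:main} exceeds Mansour's lower bound by a factor of $\log s$. Does $O(\log s)^{d-1}\cdot\log(1/\eps)$-wise independence suffice for all $\eps$? Even with Tal's sharper tail bound, the factor $s^d$ in Corollary~\ref{cor:transfer} prevents our proof from showing this.

\paragraph{Avoiding restrictions.}
Random restrictions enter only through Theorem~\ref{thm:tails}. Can that theorem also be proved by an induction from the output gate, in the manner of Lemma~\ref{lem:support}?

\appendix

\section{The upper bounds for probabilistic polynomials}\label{app:pp}

Nothing above depends on this appendix. It proves Theorems 1 and 2 of~\cite{HS} by the argument of that paper, except that an explicit formula replaces the discussion of pseudo-majorities. A random real polynomial $P$ \emph{has error $\eps$} for a Boolean function $f$ if $\Pr[P(x)\neq f(x)]\leq\eps$ for every $x\in\{0,1\}^n$.

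\paragraph{Error reduction.}
Suppose $P$ has error $1/2-\gamma$ and degree at most $D$, and $|P|\leq L$ on the cube. Take an odd number $\ell$ of independent copies $P_1,\dots,P_\ell$, and put
\[
T_I=\prod_{i\in I}P_i\prod_{i\notin I}(1-P_i)\quad(I\subseteq[\ell]),\qquad R=\sum_{|I|>\ell/2}T_I .
\]
If most $P_i(x)$ are $0$, every term of $R(x)$ vanishes. If most are $1$, every other $T_I(x)$ vanishes, and $R(x)=1$ because $\sum_IT_I=1$. By Hoeffding's inequality, $R$ has error at most $e^{-2\gamma^2\ell}$, which is at most $\eps$ for some $\ell=O(\gamma^{-2}\log(1/\eps))$. Moreover, $\deg R\leq\ell D$ and $|R|\leq(2L+1)^\ell$ on the cube.

\paragraph{Circuits.}
We recall the construction of~\cite{BRS,Tarui}. To compute the OR of at most $s$ bits $y_i$, draw $O(\log s)$ independent sets $S$ for each $j\in[w+1]$, including each index independently with probability $2^{-j}$. Let $Q=1-\prod_S(1-\sum_{i\in S}y_i)$, where the product has $b=O(\log^2s)$ factors. Then $Q(0)=0$. If $y$ has weight $a\geq1$, choose $j$ with $1/4<a2^{-j}\leq1/2$. Each set drawn for this $j$ contains exactly one $1$ with probability $a2^{-j}(1-2^{-j})^{a-1}\geq1/8$. So, with enough sets, $Q$ has error at most $1/(4s)$.

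Substitute these polynomials for the gates of a circuit in $\AC^0(s,d)$, using De Morgan's laws. The result has error at most $1/4$ and degree at most $b^d$. If all $|y_i|\leq L$, where $L\geq1$, then $|Q|$ and $|1-Q|$ are at most $(3sL)^b$. So the result is bounded by $\exp((\log s)^{O(d)})$ on the cube. Error reduction now gives error $\eps$ with degree $(\log s)^{O(d)}\log(1/\eps)$ and absolute value at most $\exp((\log s)^{O(d)}\log(1/\eps))$.

\end{document}
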